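# Sullivan solenoids of every genus as holomorphic laminations of the projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deroin embedded the Sullivan solenoid of genus two in $\mathbf{CP}^2$ with $\varepsilon$-holomorphic leaves, for every $\varepsilon>0$. We show that one can take $\varepsilon=0$, in every genus. The images are minimal Lipschitz laminations with hyperbolic holonomy. The complex structure has to change: no transversally locally constant structure is induced by a holomorphic embedding with Lipschitz image. In genus zero, $K$-quasiconformal embeddings of this kind exist exactly when $K>1$. Finally, every ample curve on a smooth projective surface is a Hausdorff limit of minimal holomorphic solenoids.

## 1. Introduction

Which compact laminations can be realized by holomorphic curves in the complex projective plane $\mathbf P^2$? Ghys [Gh] asked whether there is any minimal example other than an algebraic curve. The question comes from the exceptional minimal set problem. Such a set would be a lamination with no transverse invariant measure [CLS] and with a loop of hyperbolic holonomy [BLM]. Dujardin's survey [Du] records that a negative answer was generally expected.

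More is known in higher dimension. Ghys [Gh] and Deroin [D2] constructed many holomorphic maps from laminations to projective spaces. Fornæss, Sibony and Wold [FSW] embedded towers of coverings of a curve in $\mathbf P^3$. In the plane, the literature mostly gives constraints, such as uniqueness of the harmonic current [FS]. The preprint [DK] announces a plane example with totally geodesic leaves. Such leaves are lines, which meet, so this is not a lamination in the sense used here.

The closest work is Deroin's [D1]. He introduces versions $\mathcal S_g$ of Sullivan's solenoid $\mathcal S_0$ [Su], whose leaves have infinite genus when $g\ge1$. For every $\varepsilon>0$ he embeds $\mathcal S_2$ in $\mathbf P^2$ with tangent planes within angle $\varepsilon$ of being complex. He conjectures that some holomorphic solenoid without compact leaves exists in $\mathbf P^2$.

We treat the finer problem in which the solenoid, its complex structure, or the ambient surface is prescribed. Our main result is that *for every $g\geq0$, the solenoid $\mathcal S_g$ embeds smoothly in $\mathbf P^2$ with holomorphic leaves* (Theorem 7.1). Any one value of $g$ gives Deroin's conjecture. The case $g=2$ is his theorem with $\varepsilon=0$.

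Our laminations have Lipschitz holonomy. In this class, *the complex structure of $\mathcal S_g$ cannot be kept, although for $g=0$ it can be changed as little as one wishes* (Theorem 8.1 and Corollary 8.2). We also show that *on every smooth projective surface, the support of every effective ample divisor is a Hausdorff limit of minimal holomorphic solenoids with hyperbolic holonomy* (Theorem 7.2).

## 2. Structure of the proof

Section 3 recalls the solenoids $\mathcal S_g$. In Section 4 we build coordinates along a curve that degenerates to a triangle of lines, in the manner of Viro's patchworking. At one vertex the curve has the shape $XY^2=\text{const}$. This neck, which doubles the number of sheets, is taken from [D1].

The solenoid is the limit of graphs $U_k$ with $2^k$ sheets. They are disjoint if the differences $d_k=U_k-U_{k-1}$ change sign between twin sheets, do not vanish, and decrease quickly. We therefore take the logarithms of the ratios $d_k/d_{k-1}$ as unknowns. The use of logarithms is the idea behind the Carleman–Bers–Vekua similarity principle. Together these unknowns satisfy a $\bar\partial$-equation on a half-cylinder, with summable errors.

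To create handles, we let twin sheets cross at one very deep level and resolve the crossings at the next. All later sheets must then pass through these handles, which imposes infinitely many matching conditions. Section 5 solves them by a nearly diagonal system of peak functions, a standard method also used in [D2]. Here the peaks have to be logarithmic. Section 6 solves the nonlinear problem, and Section 7 proves that the result is embedded.

Section 8 proves the obstruction. It is a laminated analogue of Van de Ven's theorem [V] on the splitting of the normal sequence.

## 3. Solenoids

A *solenoid* is a compact surface lamination with totally disconnected transversals. A map on it is *smooth* if it is smooth along the leaves, with transversally continuous derivatives. A *smooth embedding* is an injective smooth map that immerses the leaves.

A solenoid in a complex surface is *holomorphic* if its leaves are complex curves. It is then covered by finitely many flow boxes whose plaques are disjoint holomorphic graphs $Y=f_t(X)$ over a disc. It is *Lipschitz* if the boxes can be chosen so that
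$$|f_t(X)-f_{t'}(X)|\le C\,|f_t(X')-f_{t'}(X')|\qquad\text{for all }t,t',X,X'.$$
A loop has *hyperbolic holonomy* if, on a small transversal, its holonomy multiplies distances to the base point by factors in a compact subset of $(0,1)$.

Let $\mathbf S=\varprojlim\mathbf R/2^k\mathbf Z$. The projection $\mathbf S\to\mathbf R/\mathbf Z$ has kernel $\mathbf Z_2$, and doubling is an automorphism of $\mathbf S$. Let $\Sigma$ be a compact oriented surface of genus $g$ with two boundary circles $\partial_\pm\Sigma$. Choose $\chi:\Sigma\to\mathbf R/\mathbf Z$ restricting to a diffeomorphism on each of them. Let $\Sigma^{(k)}$ and $\widehat\Sigma$ be the pullbacks by $\chi$ of $\mathbf R/2^k\mathbf Z$ and $\mathbf S$. Both boundary components of $\widehat\Sigma$ are copies of $\mathbf S$.

**Definition 3.1.** The solenoid $\mathcal S_g$ is obtained by gluing $u\in\partial_+\widehat\Sigma$ to $2u\in\partial_-\widehat\Sigma$.

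This is the orbit space of [D1] for the cyclic tower $\Sigma^{(k)}$, which is the tower used in the embeddings of that paper. Its diffeomorphism type does not depend on $\chi$. Indeed, $\chi$ is dual to an embedded arc joining the two boundary circles, and any two such arcs differ by a diffeomorphism.

The holonomy on the transversal $\mathbf Z_2$ is generated by $t\mapsto t+1$ and $t\mapsto2t$. Hence $\mathcal S_g$ is minimal and has no transverse invariant measure.

A complex structure on $\mathcal S_g$ is *transversally locally constant* if its restriction to $\widehat\Sigma$ is pulled back from some $\Sigma^{(k)}$. The structures in [D1] are of this kind. For $g=0$, Sullivan's structure is the one in which $\Sigma$ is a fundamental annulus of $w\mapsto w^2$.

## 4. Coordinates along a triangle

Let $L$ be large and put $\tau=e^{-60L}$. In Sections 4–6, implied constants depend only on $g$, and $o(1)$ refers to $L\to\infty$, uniformly in all other variables. We write $s=x+iy$ and $\bar\partial=\partial_x+i\partial_y$.

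### 4.1. Three charts

In homogeneous coordinates put $w_0=X_1/X_0$, $w_1=X_2/X_1$ and $w_2=\tau X_0/X_2$, so that $w_0w_1w_2=\tau$. Indices $j$ are taken modulo $3$. Set
$$(q_0,q_1,q_2)=(1,1,2),\qquad A_j(s)=\tau e^{-(1+q_j+1/q_{j-1})s}.$$
Thus $A_0=\tau e^{-5s/2}$, $A_1=\tau e^{-3s}$ and $A_2=\tau e^{-4s}$. Let $\Psi_j(s,Y)$ be the point where
$$w_j=e^s,\qquad w_{j+1}=e^{q_js}Y.$$
The map $\Psi_j$ is a biholomorphism from $(\mathbf C/2\pi i\mathbf Z)\times\mathbf C$ onto $\{X_jX_{j+1}\ne0\}$.

Consider the cylinders
$$B_k=\{-26L-2\le x\le-13L+1\}\,/\,2^{k+1}\pi i\mathbf Z .$$
Their *entrance* is the band $|x+26L|\le2$, and their *exit* is the band $|x+13L|\le1$. The map $s\mapsto2s$ identifies the exit of $B_k$ with the entrance of $B_{k+1}$. The three *seams* are the bands $b_jL-3\le x\le b_jL-2$, where $(b_0,b_1,b_2)=(-22,-18,-13)$.

The values of $L^{-1}\log|A_j|$ are as follows.

| $x/L$ | $-26$ | $-22$ | $-18$ | $-13$ |
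|---|---|---|---|---|
| $A_0$ | $5$ | $-5$ | $-15$ | $-27.5$ |
| $A_1$ | $18$ | $6$ | $-6$ | $-21$ |
| $A_2$ | $44$ | $28$ | $12$ | $-8$ |

Put $M_0=1$, $M_1=1/A_1$, $M_2=1/(A_1A_2)$ and $W=M_0+M_1+M_2$. On seam $j$, and on the exit when $j=2$, the table gives
$$W/M_j=1+O(e^{-5L}),\qquad A_0/M_j=O(e^{-5L}).\tag{4.1}$$
On the entrance, $W/A_0=O(e^{-5L})$.

### 4.2. Joining the charts

We define a map $\Theta(s,u)$ from a subset of $B_0\times\mathbf C$ to $\mathbf P^2$. To the left of seam $0$ (for $j=0$), and between seams $j-1$ and $j$ (for $j=1,2$), put
$$\Theta(s,u)=\Psi_j(s,u/M_j).$$
On seam $j$, write $q=q_j$ and $u=M_j(1+\varphi)$ with $\varphi$ small. Let $\lambda(x)$ be a translate of a fixed cutoff, rising from $0$ to $1$ inside the seam. Put
$$\Theta=\Psi_j\big(s-\lambda\nu/q,\ e^\nu\big),\qquad \nu=(1-\lambda)\log(1+\varphi)+\lambda q\log(1+\varphi/q).\tag{4.2}$$

Where $\lambda=0$ this agrees with the preceding formula. Where $\lambda=1$, the relation $w_0w_1w_2=\tau$ turns it into $\Psi_{j+1}\big(qs,A_{j+1}(qs)(1+\varphi/q)\big)$. For $j=0,1$ this equals $\Psi_{j+1}(s,u/M_{j+1})$, so the definitions match.

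To the right of seam $2$ we keep (4.2) with $\lambda=1$. On the exit we then have
$$\Theta(s,u)=\Theta(2s,T(s,u)),\qquad T(s,u)=\tfrac12A_0(2s)\big(1+u/M_2(s)\big).\tag{4.3}$$
The map $\Theta$ is holomorphic off the seams.

**Lemma 4.1.** *On seam $j$, the image of a $C^1$ graph $u=M_j(1+\varphi(s))$ has complex tangent planes if and only if*
$$\mathcal E(\varphi):=\bar\partial\varphi-\alpha(x,\varphi)\,\partial_y\varphi-\beta(x,\varphi)=0 .$$
*The functions $\alpha,\beta$ are smooth, holomorphic in $\varphi$, supported in the seam, and independent of $L$ up to translation. Moreover $\alpha=O(\varphi)$ and $\beta=O(\varphi^2)$.*

*Proof.* The functions $S=s-\lambda\nu/q$ and $\nu$ are holomorphic coordinates on $\mathbf P^2$. The condition is that $dS\wedge d\nu$ vanish on the graph, that is,
$$\partial_x\nu+i(1-\lambda'\nu/q)\,\partial_y\nu=0.$$
Substituting $\nu=\nu(x,\varphi)$ gives $\alpha=i\lambda'\nu/q$ and $\beta=-\nu_x/\nu_\varphi$. The orders of vanishing follow from $\nu=\varphi+O(\varphi^2)$. ∎

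Let $\Omega\subset B_0\times\mathbf C$ be the set where
$$|u-W-A_0|\le e^{-2L}\max(|A_0|,|M_0|,|M_1|,|M_2|)$$
for one of the two determinations of $A_0$.

**Lemma 4.2.** *For $L$ large, $\Theta$ is a local diffeomorphism near $\Omega$. Two distinct points of $\Omega$ have the same image only if they are related by (4.3).*

*Proof.* Within distance $L/2$ of a seam, $\varphi=o(1)$ on $\Omega$, and (4.2) remains valid with $\lambda$ extended by $0$ and $1$. For seam $2$ we include the points near the entrance by means of (4.3); the sign of $A_0$ selects one of the two halves of $s$.

On such a region $(s,\varphi)\mapsto(S,\nu)$ is a local diffeomorphism. It is injective: $s$ is the fixed point of the contraction $s\mapsto S+\lambda(\operatorname{Re}s)\nu/q$, and $\nu$ then determines $\varphi$. Between consecutive seams, $\Theta$ is a chart.

It remains to separate distant regions. Between seams $j-1$ and $j$ the table gives
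$$u/M_j=1+A_j+o(\max(1,|A_j|)).$$
Consider the triangle with vertices
$$V_0=(-24,-24,-12),\qquad V_1=(-20,-20,-20),\qquad V_2=(-30,-15,-15).$$
Attach to these vertices rays of directions $(0,-1,1)$, $(1,0,-1)$, $(-1,1,0)$ respectively. The rays lie at positive distance from one another, and each meets the triangle only at its origin.

In region $j$, the vector $L^{-1}(\log|w_0|,\log|w_1|,\log|w_2|)$ lies within $O(1/L)$ of a tripod centred at $V_j$. The tripod consists of the ray and of parts of the two adjacent sides. The three tripods meet only at the three points corresponding to the seams. Also, only region $j$ can meet the line $X_{j+2}=0$.

Two points with the same image therefore lie between the same two seams, or within $L/2$ of the same seam. Both cases have been treated. ∎

## 5. The linear problem

### 5.1. Interpolation

Let $\mathbf H=\{\operatorname{Re}z<0\}/2\pi i\mathbf Z$, and put $c_a=(2a-1)/2^{g+1}$ for $1\le a\le g$. Given a small $\eta>0$, a *marked pair of rank* $j\ge0$ is a pair $P=(\zeta_P,\zeta'_P)$ of points of $\mathbf H$ of the form
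$$\zeta_P=2^{-j}\big(-\eta+i\pi(2m+c_a)\big),\qquad \zeta_P'=\zeta_P+i\pi2^{-j},\qquad m\in\mathbf Z .$$
The imaginary parts of the marked points of rank $j$ are distinct odd multiples of $\pi2^{-j-g-1}$. For $g=0$ there are no marked points. Put $\theta=2/\log(1/\eta)$.

**Lemma 5.1.** *One can fix $\eta$, depending on $g$, so that $\theta<1/2$ and the following holds. If $|a_P|\le2^{-\theta\operatorname{rank}P}$ for all $P$, there is a holomorphic function $H$ on $\mathbf H$ with*
$$H(\zeta_P)-H(\zeta_P')=a_P,\qquad |H|\lesssim e^{\operatorname{Re}z},\qquad |H'|\lesssim|\operatorname{Re}z|^{\theta-1}.$$
*It depends linearly on $(a_P)$, and continuously for pointwise convergence.*

*Proof.* For $P$ of rank $j$ put
$$F_P(z)=\theta\int_{\eta2^{-j}}^{\sqrt\eta\,2^{-j}}\frac{dr}{e^{\,r+i\operatorname{Im}\zeta_P-z}-1},\qquad E_{QP}=F_P(\zeta_Q)-F_P(\zeta_Q').$$
We show that the matrix $E$ is close to the identity for the norm $\sup_P2^{\theta\operatorname{rank}P}|a_P|$. Until $\eta$ is fixed, constants are independent of it.

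Direct integration gives $E_{PP}=1+O(\theta)$. Fix $Q$ of rank $l$. Let $D,D'$ be the distances in $\mathbf R/2\pi\mathbf Z$ from $\operatorname{Im}\zeta_P$ to $\operatorname{Im}\zeta_Q$ and $\operatorname{Im}\zeta_Q'$. Then $D+D'\ge\pi2^{-l}$, and
$$|E_{QP}|\lesssim\theta\,2^{-l}\int_{\eta2^{-j}}^{\sqrt\eta\,2^{-j}}\frac{dr}{(r+D)(r+D')}.$$
We must bound $\sum_{P\ne Q}2^{\theta(l-j)}|E_{QP}|$.

*Ranks $j\ge l$.* Here $D,D'$ are nonzero multiples of $\pi2^{-j-g-1}$. Rank $j$ contributes, before weighting, at most a constant times
$$\theta\sqrt\eta\,\sum_P\frac{2^{-j-l}}{DD'}\lesssim\theta\sqrt\eta\,(1+j-l).$$
The weighted total is $O(\sqrt\eta/\theta)$.

*Ranks $j<l$.* The pairs with $\min(D,D')\ge2^{-j}$ contribute $O(\theta\sqrt\eta\,2^{j-l})$ in rank $j$, so their weighted total is $O(\theta)$.

There remain $O(1)$ pairs in each rank. They contribute $O\big(\theta2^{-l}/(\eta2^{-j}+D_j)\big)$, where $D_j\gtrsim2^{-l}$ is the least value of $\min(D,D')$ in rank $j$. Since $\eta^{-\theta}=e^2$, the ranks with $2^{l-j}\ge1/\eta$ have weighted total $O(\theta)$.

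For the other ranks the weight is at most $e^2$. An interval of length $2^{m+1-l}$ contains at most one imaginary part of rank $\le l-m-g-2$. So at most $O(1+m)$ ranks $j<l$ have $D_j\le2^{m-l}$. It follows that
$$\sum_{j<l}2^{-l}/D_j\lesssim\sum_{m\ge0}(1+m)2^{-m}\lesssim1,$$
and these ranks also contribute $O(\theta)$.

Thus $\|E-I\|\lesssim\theta+\sqrt\eta/\theta$. Fix $\eta$ so that $\|E-I\|<1/2$ and $\theta<1/2$, and set $H=\sum_P(E^{-1}a)_PF_P$.

The sum of $|F'_P(z)|$ over rank $j$ is $O(1/(2^{-j}+|\operatorname{Re}z|))$. Multiplying by $2^{-\theta j}$ and summing gives the bound on $H'$. For $\operatorname{Re}z\le-1$ we have $|F_P|\lesssim2^{-j}e^{\operatorname{Re}z}$. Together with integration of $H'$, this gives the bound on $H$. Continuity follows by dominated convergence. ∎

### 5.2. The model ratio

Put $z_a=-\eta+i\pi c_a$ and
$$Z(z)=\prod_{a=1}^g\frac{1-e^{2z-2z_a}}{(1-e^{4z-2z_a})^2}.$$
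This function is $\pi i$-periodic. It has simple zeros at the marked points of rank $0$, double poles at those of rank $1$, and no other zeros or poles.

For $P$ of rank $j\ge1$, let $a_P$ be the principal logarithm of
$$\lim_{h\to0}\ (e^{-19z}Z)(\zeta'_P+h)\big/(e^{-19z}Z)(\zeta_P+h).$$
Then $a_P=O(2^{-j})$. Put $a_P=0$ in rank $0$. Apply Lemma 5.1, and average the solution with its translate by $\pi i$ to obtain a $\pi i$-periodic solution $H$. The function $R=e^{-19z}Ze^H$ is independent of $L$ and satisfies
$$R(z+\pi i)=-R(z),\qquad \lim_{h\to0}\frac{R(\zeta'_P+h)}{R(\zeta_P+h)}=1\quad(\operatorname{rank}P\ge1).\tag{5.1}$$

### 5.3. A Cousin problem

From now on $L=2^n\eta/20$, where $n$ is a large integer. Embed $B_k$ in $\mathbf H$ by $z=s/2^k$. For $k\ge n$, the marked pairs of rank $k-n$ become the pairs
$$p=-20L+2^n\pi i(2m+c_a),\qquad p'=p+2^n\pi i$$
of $B_k$. For $k>n$, let $B_k^*$ be $B_k$ minus the open unit discs about its marked points. The surrounding annuli of radii $1$ and $2$ are called *collars*. For $k\le n$ put $B_k^*=B_k$.

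Write $\|\cdot\|_0$ and $\|\cdot\|_1$ for the $C^{0,1/2}$ and $C^{1,1/2}$ norms in the variable $s$. Let $\mathcal V$ be the space of sequences $v_k\in C^{1,1/2}(B_k^*)$, $k\ge0$, which are holomorphic off the seams and satisfy $v_n(p)=v_n(p')$ for the pairs of $B_n$. Put
$$[v]=\sup_k\big(\sup|v_k|+2^{\theta k}\|\nabla v_k\|_0\big),\qquad [v]_*=\|v_0\|_1+\|v_1|_{\rm entrance}\|_1 .$$

The *data* of the problem are:

- functions $f_k$ on $B_k$, supported in the seams;
- holomorphic functions $J_k$ on the exit of $B_k$, with $J_k=0$ for $k\ge2$;
- holomorphic functions $N_k$ on the collars of $B_k$, for $k>n$.

Their sizes are
$$\mu=\sup_k2^{\theta k}(\|f_k\|_0+\|J_k\|_1+\|N_k\|_1),\qquad\mu_*=\|f_0\|_0+\|J_0\|_1 .$$

**Proposition 5.2.** *There is $v\in\mathcal V$, depending linearly on the data, such that:*

*(a) $\bar\partial v_k=f_k$;*

*(b) $v_{k+1}(2s)-v_k(s)=J_k(s)$ on the exit of $B_k$;*

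*(c) for $k>n$, the function $v_k+N_k$ extends holomorphically from each collar to its disc, with equal values at $p$ and $p'$.*

*It satisfies $[v]\lesssim L^2\mu$ and $[v]_*\lesssim L^2(\mu_*+e^{-2L}\mu)$. When $\mu$ stays bounded, pointwise convergence of the data implies that of $v$.*

*Proof.* On each exit choose a cutoff $\psi$ equal to $0$ near the left edge and $1$ near the right edge. On each collar choose $\psi$ equal to $1$ near the inner circle and $0$ near the outer one. We seek a single function $V$ on $\mathbf H$ and put $v_k=V$, with these exceptions:

- $v_k=V-\psi J_k$ on the exit of $B_k$;
- $v_{k+1}=V+(1-\psi)J_k$ on the entrance of $B_{k+1}$;
- $v_k=V-\psi N_k$ on the collars.

The conditions become $\bar\partial V=f$ and $V(\zeta_P)=V(\zeta'_P)$ for all $P$. Here $f$ is assembled from the $f_k$, $J_k\bar\partial\psi$ and $N_k\bar\partial\psi$. Since $|\operatorname{Re}z|\asymp L2^{-k}$ on $B_k$, in the coordinate $z$ we have $|f|\lesssim L\mu|\operatorname{Re}z|^{\theta-1}$. The function
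$$V_0(z)=-\frac1{2\pi}\int_{\mathbf H}\frac{f(\zeta)}{e^{\zeta-z}-1}\,dA(\zeta)$$
solves $\bar\partial V_0=f$ and is $O(L^2\mu)$.

For $|z-z'|\le1$, the kernels at $z$ and $z'$ differ by $O\big(|z-z'|/(|\zeta-z||\zeta-z'|)\big)$, with distances taken on the cylinder. The integral
$$\int_{\mathbf C}\frac{|\operatorname{Re}\zeta|^{\theta-1}}{|\zeta-a||\zeta-b|}\,dA(\zeta)$$
is bounded uniformly for $|a-b|=1$. Rescaling gives $|V_0(z)-V_0(z')|\lesssim L\mu|z-z'|^\theta$.

Lemma 5.1 now provides a holomorphic $H_0$ such that $V=V_0-H_0$ takes equal values on each marked pair. The oscillation of $V$ on unit discs centred in $B_k$ is $O(L^2\mu2^{-\theta k})$. The interior Schauder estimate for $\bar\partial$ then gives the bound on $[v]$.

The part of $f$ coming from $f_0$ and $J_0$ contributes $O(L^2\mu_*)$ to $[v]_*$. The rest of $f$ is supported in $\operatorname{Re}z\ge-11L-2$. Its transform, like $H_0$, is holomorphic and $O(L^2\mu\,e^{\operatorname{Re}z+11L})$ on $\operatorname{Re}z\le-12L$. Since $[v]_*$ only involves $\operatorname{Re}z\le-13L+1$, the second bound follows. The last assertion follows by dominated convergence. ∎

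## 6. Separating the sheets

Let
$$\mathcal K=\{v\in\mathcal V:\ [v]\le e^{-3L},\ [v]_*\le e^{-4L}\}.$$
This is a nonempty compact convex subset of $\prod_kC^1(B_k^*)$. For $v\in\mathcal K$ define
$$U_0=W(1+2v_0),\qquad d_1=A_0e^{v_1},$$
$$\rho_k=\tfrac12\tau^3R(s/2^k)\,e^{v_k},\qquad d_k=\rho_kd_{k-1}\quad(k\ge2),\qquad U_k=U_{k-1}+d_k\quad(k\ge1).$$
These are functions on $B_k^*$, lower levels being pulled back by periodicity.

For $k\ge2$ we have $\operatorname{Re}z\ge-(26L+2)/4$ on $B_k$. Also $|Z|\lesssim L^2$ on the $\frac12$-neighbourhood of $B_k^*$. Hence $\|\rho_k\|_1\lesssim L^2e^{-56L}$. In particular, for $L$ large,
$$\|\rho_kF\|_1\le e^{-50L}\|F\|_1\ \text{ on seams and collars},\qquad|\rho_k|\le e^{-50L}\ \text{ on }B_k^*.\tag{6.1}$$

In $\mathbf H$, the seams stay a fixed distance away from the zeros and poles of $Z$. The bound on $H'$ therefore gives
$$\|\nabla\log\rho_k\|_0\lesssim2^{-\theta k}\quad\text{on the seams.}\tag{6.2}$$
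For $k\ge n+2$ this holds on all of $B_k^*$.

Finally, (5.1) and $A_0(s+2\pi i)=-A_0(s)$ give
$$d_k(s+2^k\pi i)=-d_k(s)\,e^{v_k(s+2^k\pi i)-v_k(s)}.\tag{6.3}$$

For a pair $(p,p')$ and a function $F$, write $F^+(\xi)=F(p+\xi)$ and $F^-(\xi)=F(p'+\xi)$.

**Proposition 6.1.** *For $n$ large, there is $v\in\mathcal K$ such that:*

*(i) on each seam, every $\varphi_k=U_k/M_j-1$ satisfies $\mathcal E(\varphi_k)=0$;*

*(ii) $U_{k+1}(2s)=T(s,U_k(s))$ on the exit of $B_k$, for all $k$;*

*(iii) for $k>n$ and each pair of $B_k$, the coefficients of $\Pi_k(\xi,u)=(u-U_k^+)(u-U_k^-)$ extend holomorphically to $|\xi|<2$.*

*Proof.* To each $v\in\mathcal K$ we attach data for Proposition 5.2.

**Fact I.** *There are $f_k$, with $\|f_0\|_0\lesssim e^{-8L}$ and $\|f_k\|_0\lesssim e^{-4L}2^{-\theta k}$, such that (a) implies (i).*

On seam $j$ put $h_k=d_k/M_j=\varphi_k-\varphi_{k-1}$. By (4.1), (6.1) and (6.2),
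$$\|\varphi_k\|_1\lesssim e^{-4L},\qquad\|h_k\|_1\lesssim e^{-5L-50L(k-1)},\qquad\|\nabla\log h_k\|_0\lesssim1 .$$
We have $\mathcal E(\varphi_k)-\mathcal E(\varphi_{k-1})=h_k(\bar\partial\log h_k-\Gamma_k)$, where
$$\Gamma_k=\alpha(\varphi_k)\,\partial_y\log h_k+\int_0^1\big[\alpha_\varphi(\varphi_{k-1}+rh_k)\,\partial_y\varphi_{k-1}+\beta_\varphi(\varphi_{k-1}+rh_k)\big]dr .$$
Define
$$f_0=\frac{M_j}{2W}\big(\alpha(\varphi_0)\partial_y\varphi_0+\beta(\varphi_0)\big),\qquad f_1=\Gamma_1,\qquad f_k=\Gamma_k-\Gamma_{k-1}\quad(k\ge2).$$
Condition (a) gives $\mathcal E(\varphi_0)=0$ and $\bar\partial\log h_k=\sum_{l=1}^k\bar\partial v_l=\Gamma_k$. This proves (i).

The bounds on $f_0$ and $f_1$ follow from $\alpha=O(\varphi)$ and $\beta=O(\varphi^2)$. For $k\ge2$, subtraction gives
$$\|f_k\|_0\lesssim\|\varphi_k\|_1\|\nabla\log\rho_k\|_0+\|h_k\|_1+\|h_{k-1}\|_1\lesssim e^{-4L}2^{-\theta k}.$$

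**Fact II.** *There are $J_0,J_1$, with $\|J_0\|_1\lesssim e^{-5L}$ and $\|J_1\|_1\lesssim e^{-4L}$, such that (b) implies (ii).*

Put
$$J_0(s)=\log\frac{T(s,U_0(s))-U_0(2s)}{A_0(2s)}-v_0(s),\qquad J_1(s)=-v_1(2s)-\log(Ze^H)(s/2).$$
By (4.1) and the estimate following it, the fraction equals $1+v_0+O(e^{-5L})$. This bounds $J_0$. The bound on $J_1$ follows from $[v]_*\le e^{-4L}$ and $Ze^H=1+O(e^{\operatorname{Re}z})$ near $-\infty$.

For $k=0$, condition (b) is exactly (ii). It remains to check that
$$d_{k+1}(2s)=\tfrac12A_0(2s)\,d_k(s)/M_2(s)\qquad(k\ge1).$$
For $k=1$ this follows from (b) and $A_0A_1A_2=\tau^3e^{-19s/2}$. For $k\ge2$ it follows by induction, because (b) says that $\rho_{k+1}(2s)=\rho_k(s)$.

**Fact III.** *There are $N_k$, with $\|N_k\|_1\lesssim e^{-49L}2^{-\theta k}$, such that (c) implies (iii).*

Fix a pair and put $\Delta=U_n^+-U_n^-=d_n^+-d_n^-$. By (6.3), $\Delta=(2+o(1))d_n^+$ on $|\xi|\le2$. So $\Delta$ has a simple zero at $0$ and no other zero.

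On the collar, in the norm $\|\cdot\|_1$,
$$\rho_l^-/\rho_l^+=1+O(2^{-\theta l})\qquad(l>n).$$
Indeed, the quotient of the factors $R$ equals $1$ at $\xi=0$ by (5.1), and its logarithmic derivative in $\xi$ is $O(2^{-\theta l})$. (For $l=n+1$ the double poles cancel.) Moreover $v_l^--v_l^+=O(Le^{-3L}2^{-\theta l})$, because $|p'-p|=O(L)$.

It follows that $r_k=d_k^-/d_k^+$ satisfies $r_k=-1+o(1)$ and $r_k-r_{k-1}=O(2^{-\theta k})$. Also $\|d_k^\pm/\Delta\|_1\lesssim e^{-50L(k-n)}$ by (6.1).

Put $e_k^\pm=\Pi_k(\xi,U_n^\pm)$, so that $e_n^\pm=0$. Then
$$\Pi_k=(u-U_n^+)(u-U_n^-)+e_k^++(u-U_n^+)\frac{e_k^+-e_k^-}{\Delta}.$$
Thus (iii) holds if $e_k^\pm$ extend holomorphically and $e_k^+(0)=e_k^-(0)$. A direct computation gives
$$e_k^\pm-e_{k-1}^\pm=\mp\Delta\,d_k^\pm\exp\gamma_k^\pm,\qquad \gamma_k^+=\log\Big(1-\frac{U_k^--U_n^-}\Delta-r_k\frac{U_{k-1}^+-U_n^+}\Delta\Big).$$
The function $\gamma_k^-$ is obtained by exchanging the two signs, which replaces $\Delta$ by $-\Delta$ and $r_k$ by $1/r_k$.

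Set $\gamma_n^\pm=0$ and $N_k^\pm=\gamma_k^\pm-\gamma_{k-1}^\pm$. The estimates above, with $2^{\theta n}\lesssim L$, give the bound on $N_k$.

Now assume (c). In
$$e_{n+1}^\pm=\mp\Delta\,d_n^\pm\,\rho_{n+1}^\pm\exp N_{n+1}^\pm,$$
the double zero of $\Delta d_n^\pm$ cancels the double pole of $R$, so both functions extend. Their quotient at $0$ is $1$, by (5.1), (6.3), (c) and $v_n(p)=v_n(p')$.

For $k>n+1$, the difference $e_k^\pm-e_{k-1}^\pm$ is the preceding difference multiplied by $\rho_k^\pm\exp N_k^\pm$. These two factors extend and agree at $0$, by (5.1) and (c). Induction proves Fact III.

The data so defined satisfy $\mu\lesssim e^{-4L}$ and $\mu_*\lesssim e^{-5L}$. The solution $\tilde v$ given by Proposition 5.2 therefore satisfies
$$[\tilde v]\lesssim L^2e^{-4L},\qquad[\tilde v]_*\lesssim L^2e^{-5L}.$$
Hence $\tilde v\in\mathcal K$ for $n$ large.

Each datum depends continuously on finitely many $v_k$ and their first derivatives. On the compact set $\mathcal K$, pointwise convergence implies $C^1$ convergence of each component. So $v\mapsto\tilde v$ is continuous. The Schauder–Tychonoff theorem gives a fixed point, and it satisfies (i)–(iii). ∎

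## 7. Holomorphic solenoids in the plane and in projective surfaces

**Theorem 7.1.** *For every $g\ge0$ there is a smooth embedding of $\mathcal S_g$ in $\mathbf P^2$ whose image is a holomorphic solenoid. The image is minimal and Lipschitz, and has a loop of hyperbolic holonomy. For $g=0$ and any $K>1$, the embedding can be chosen $K$-quasiconformal along the leaves for Sullivan's complex structure.*

*Proof.* Take $v$ from Proposition 6.1. By (6.1), the $U_k$ converge in leafwise $C^1$ to a function $U$ on $\widehat B^*=\varprojlim B_k^*$. Properties (i)–(iii) pass to the limit.

The group $\mathbf Z_2$ acts on $\varprojlim B_k$ by $s\mapsto s+2\pi it$. If $t$ is $2^{k-1}$ times a unit, then (6.1) and (6.3) give
$$U(s+2\pi it)-U(s)=-(2+o(1))\,d_k(s)\ne0,\tag{7.1}$$
whenever both points belong to $\widehat B^*$.

For $n$ large, all marked points project to $-20L\in B_0$. Near that point write $U^t(\xi)=U(-20L+\xi+2\pi it)$. The marked values of $t$ form the cosets $2^{n-1}(c_a+\mathbf Z_2)$. They are grouped in pairs $\{t,t+2^{n-1}\}$, with $t\in2^{n-1}(c_a+2\mathbf Z_2)$.

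Call such a pair, or a single unmarked value, a *block*. Each block defines a polynomial $\Pi=\prod_t(u-U^t(\xi))$, whose coefficients are holomorphic on $|\xi|<2$.

**Fact I.** *The curves $\{\Pi=0\}$ are pairwise disjoint. For a pair, the curve is a smooth annulus.*

Consider the winding number of $d_k$ on $|\xi|=3/2$. It is $0$ if $t$ is unmarked or $k<n$. For marked $t$, it is $+1$ if $k=n$ and $-1$ if $k>n$.

The resultant of two distinct blocks is the holomorphic function $\prod(U^t-U^{t'})$. By (7.1), each factor has winding number $0$, unless both blocks are pairs in the same coset. In that case the four factors have winding numbers $-1,-1,+1,+1$. So the resultant never vanishes, and the curves are disjoint.

The discriminant $(U^t-U^{t+2^{n-1}})^2$ of a pair has winding number $2$. If it had a double zero, $U^t$ would extend holomorphically to the disc. This is impossible, since $U^t-U_n^t=(1+o(1))d_{n+1}$ has winding number $-1$. The discriminant therefore has two simple zeros, and the curve is a smooth annulus.

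**Fact II.** *Let $\mathcal G\subset B_0\times\mathbf C$ be the union of the graph of $U$ and of these annuli. Then $\Lambda=\Theta(\mathcal G)$ is a holomorphic solenoid diffeomorphic to $\mathcal S_g$.*

The graph lies in $\Omega$ because $[v]\le e^{-3L}$. So do the annuli, by the maximum principle applied on each of them to $u-U_0$.

By (7.1) and Fact I, $\mathcal G$ is an injective image of $\widehat B^*$ with one annulus attached for each pair. By Lemma 4.2 and (ii), the only identifications made by $\Theta$ are those of $s$ in the exit with $2s$ in the entrance.

Locally, $\Lambda$ is thus a $C^1$-continuous family of disjoint surfaces indexed by a Cantor set. Their tangent planes are complex by Lemma 4.1, so they are holomorphic curves. Cauchy's estimates then show that the parametrization is smooth.

The annuli vary continuously with the pair, so they form a locally trivial family with parametrized boundary. This family is trivial because its base is totally disconnected.

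Let $\Sigma$ be the part $-26L\le x\le-13L$ of $B_n$, with a tube joining $p$ to $p'$ for each of its $g$ pairs. Extend $\chi=y/(2^{n+1}\pi)$ so that it increases by $1/2$ along each tube. The part of $\mathcal G$ over $-26L\le x\le-13L$ is then $\widehat\Sigma$, and its ends are glued by doubling. This proves Fact II.

Minimality is a property of $\mathcal S_g$. The real segment $[-26L,-13L]$ closes up to a loop with holonomy $t\mapsto2t$. By (7.1), this holonomy multiplies small distances to the base point by $(1+o(1))|\rho_k(-26L)|\asymp\tau^3$, with $k$ large. It is therefore hyperbolic.

For the Lipschitz property, constants may depend on $L$. Outside the annuli, the distance between nearby plaques is comparable to $|d_k|$ by (7.1). By (6.2), $\nabla\log d_k$ is bounded there independently of $k$.

On an annulus $\{\Pi=0\}$, the distance to a nearby annulus $\{\Pi'=0\}$ is comparable to $|\Pi'|$. The values of $|\Pi'|$ on the two boundary circles are all comparable, since $|r_k|\asymp1$. The maximum principle for $\Pi'$ and $1/\Pi'$ extends this to the interior. So $\Lambda$ is Lipschitz.

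For $g=0$, the coordinate $w=e^s$ defines Sullivan's structure. The embedding is holomorphic off the seams. On a seam, $s-\lambda\nu/q$ is a holomorphic coordinate on the image, and it is $C^1$-close to $s$ when $L$ is large. ∎

**Theorem 7.2.** *Let $X$ be a smooth projective surface and $C$ the support of an effective ample divisor. Then $C$ is a Hausdorff limit of minimal holomorphic solenoids of $X$ which have no compact leaf and have a loop of hyperbolic holonomy. In particular, this holds for every algebraic curve in $\mathbf P^2$.*

*Proof.* Let $\Lambda$ be given by Theorem 7.1 with $g=0$. A holomorphic solenoid does not locally disconnect the ambient surface, and its complement is locally pseudoconvex. By Takeuchi's theorem [T], a locally pseudoconvex proper subdomain of $\mathbf P^2$ is Stein. So $\mathbf P^2\setminus\Lambda$ is Stein, and $\Lambda$ meets every line.

Take a section defining a very ample multiple of the divisor, and two general sections of the same bundle. They give a finite map $F:X\to\mathbf P^2$ with $C=F^{-1}(\ell)$ for a line $\ell$. Let $D$ be its branch curve. Over the complement of a finite set $D_0\subset D$, the map $F$ has local forms $(a,b)\mapsto(a,b^m)$.

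We put $\Lambda$ in general position by translation, as in Kleiman's theorem. By (6.1) and Cauchy's estimates, the plaques and their tangents depend in a Lipschitz way on $t$ for the metric $|t-t'|_2^2$. The set of tangent flags of $\Lambda$ therefore has Hausdorff dimension at most $5/2$.

The group $\mathrm{PGL}_3(\mathbf C)$ has real dimension $16$ and acts transitively on the flag manifold, of real dimension $6$. The elements $h$ for which $h\Lambda$ is tangent to $D\setminus D_0$ form a set of dimension at most $5/2+2+10$. Those for which $h\Lambda$ meets $D_0$ form a set of dimension at most $5/2+12$. Both sets have measure zero. For every other $h$, the local forms show that $\Lambda'=F^{-1}(h\Lambda)$ is a holomorphic solenoid.

By contracting towards $\ell$ from a point outside $\Lambda\cup\ell$, we can choose such an $h$ with $h\Lambda$ in any given neighbourhood of $\ell$. Since $h\Lambda$ meets every line, it is then Hausdorff close to $\ell$. Since $F$ is finite and open, $\Lambda'$ is Hausdorff close to $C$. It has no compact leaf. A suitable power of the hyperbolic loop, moved off $D$, lifts to a hyperbolic loop.

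It remains to prove minimality. The surface $X\setminus\Lambda'$ is connected, and it is Stein because it is finite over a Stein surface. By Hartogs' theorem it has one end, so $\Lambda'$ is connected.

Let $M\subset\Lambda'$ be nonempty, closed and saturated. Count with multiplicity the points of $M$ over a point of $h\Lambda$. This number is upper semicontinuous and constant along leaves, hence constant by minimality of $h\Lambda$. Therefore all points of $\Lambda'$ near a point of $M$ belong to $M$. So $M$ is open, and $M=\Lambda'$. ∎

## 8. Transverse variation of the complex structure

**Theorem 8.1.** *Give $\mathcal S_g$ a transversally locally constant complex structure. Then it has no holomorphic embedding in $\mathbf P^2$ with Lipschitz image.*

*Proof.* Suppose that $\Phi$ is such an embedding. Candel's theorem [Ca] states that a compact Riemann surface lamination without transverse invariant measure has hyperbolic leaves and a continuous Poincaré metric. We use this metric, with curvature $-1$.

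Let $\mathcal P_k$ be the compact space of pairs $(p,p')$ in a fibre of $\widehat\Sigma\to\Sigma$ which differ by $2^k$ times a unit. Doubling glues $\mathcal P_k$ to $\mathcal P_{k+1}$. For $k_0$ large, $\mathcal P=\bigcup_{k\ge k_0}\mathcal P_k$ is a lamination with boundary, and $p'$ depends holomorphically on $p$ along its leaves. This is where the hypothesis on the complex structure is used.

Call $k$ the *depth*, and let $d$ be the leafwise distance on $\mathcal P$ lifted from the first factor. For $\omega=(p,p')$, let $\sigma(\omega)$ be the Fubini–Study distance from $\Phi(p')$ to $\Phi(p)$. Let $\delta(\omega)$ be the distance from $\Phi(p')$ to the plaque through $\Phi(p)$. Then $0<\delta\le\sigma<1$, and $\sigma\to0$ as the depth tends to infinity. The Lipschitz hypothesis gives
$$|\log\delta(\omega)-\log\delta(\omega')|\le C_0(1+d(\omega,\omega')).\tag{8.1}$$

Consider a sequence $\omega_m=(p_m,p_m')$ whose depth tends to infinity. Uniformize the leaf of $p_m$ by the unit disc, centred at $p_m$. Every smaller disc lifts to $\mathcal P$ for $m$ large. Composing with $\Phi$ gives two holomorphic maps $u_m,\tilde u_m$. Along a subsequence they converge to the same immersion $u$, with $|u'(\xi)|\asymp(1-|\xi|^2)^{-1}$.

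By (8.1), the differences of the local graphs, divided by $\delta(\omega_m)$, subconverge to a nowhere vanishing holomorphic section $Y$ of the normal bundle of $u$. Its norm is $|Y|=\lim\delta/\delta(\omega_m)$.

If $\sigma/\sigma(\omega_m)$ is locally bounded, then $(\tilde u_m-u_m)/\sigma(\omega_m)$, computed in charts, subconverges to a holomorphic section $V$ of $u^*T\mathbf P^2$. It satisfies $|V|=\lim\sigma/\sigma(\omega_m)$ and $|V(0)|=1$.

Write $\langle\cdot\rangle_r$ for the mean over $|\xi|=r$. Let $\hat u$ be a lift of $u$ to $\mathbf C^3\setminus\{0\}$ with $\|\hat u(0)\|=1$, and put
$$a(r)=\langle\log\|\hat u\|\rangle_r\ge0,\qquad b(r)=-\log(1-r^2).$$
The hyperbolic radius of the circle is $b(r)+O(1)$. Since $Y\wedge u'$ is a nowhere vanishing section of $u^*\mathcal O(3)$,
$$\langle\log|Y|\rangle_r=-3a(r)-b(r)+O(1).\tag{8.2}$$
If $\hat V$ represents $V$, then $|V|=\|\hat u\wedge\hat V\|/\|\hat u\|^2$ with $\hat u\wedge\hat V$ holomorphic. Hence
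$$\langle\log|V|\rangle_r\ge-2a(r)-O(1).\tag{8.3}$$
If $V$ is tangent to $u$, it is a holomorphic multiple of $u'$, and then
$$\langle\log|V|\rangle_r\ge b(r)-O(1).\tag{8.4}$$

**Fact.** *The ratio $\sigma/\delta$ is bounded on $\mathcal P$.*

The ratio $\sigma/\delta^\gamma$ is bounded for $\gamma=0$. We show that boundedness for some $\gamma<1$ implies boundedness for $\gamma'=\min(1,\gamma+1/(4C_0))$. Finitely many steps then reach $\gamma=1$.

Suppose that $Q=\log(\sigma/\delta^{\gamma'})$ tends to infinity along a sequence $\omega_m^0$. By (8.1) and the hypothesis on $\gamma$, we have $Q\le C_m+d(\cdot,\omega_m^0)/4$ on the leaf of $\omega_m^0$. As in Ekeland's principle, choose $\omega_m$ maximizing $Q-d(\cdot,\omega_m^0)/2$ on that leaf. Then
$$Q(\omega_m)\to\infty,\qquad Q\le Q(\omega_m)+d(\cdot,\omega_m)/2 .$$

The depth of $\omega_m$ tends to infinity, and $\sigma/\sigma(\omega_m)$ is locally bounded. So $V$ exists, and
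$$|V|\le|Y|^{\gamma'}e^{d(0,\cdot)/2}.$$
Since $\delta(\omega_m)/\sigma(\omega_m)\to0$, (8.1) shows that $V$ is tangent to $u$. Now (8.2) and (8.4) give $b(r)\le b(r)/2+O(1)$, which is false as $r\to1$. This proves the Fact.

Thus $\sigma\asymp\delta$, and any sequence of depth tending to infinity yields sections with $|V|\asymp|Y|$. By (8.2) and (8.3), $a(r)+b(r)$ is bounded above. This is a contradiction. ∎

**Corollary 8.2.** *Sullivan's solenoid has a leafwise $K$-quasiconformal embedding onto a Lipschitz holomorphic solenoid of $\mathbf P^2$ if and only if $K>1$.*

*Proof.* Combine Theorems 7.1 and 8.1. ∎

**Remark 8.3.** The construction does not produce a holomorphic foliation tangent to $\Lambda$. It therefore does not decide the exceptional minimal set problem.

**Question 8.4.** Does Theorem 8.1 hold without the Lipschitz hypothesis? The proof uses it only through (8.1), and we have not been able to remove it.
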